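\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{question}[proposition]{Question}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Hy}{\mathbb H}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fw}{\mathfrak w}
\newcommand{\sw}{\mathsf w}
\newcommand{\cN}{\mathcal N}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}

\title{Nonexistence for the fully nonlinear Yamabe problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
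In every odd dimension $n\ge201$, we find a smooth metric on $\Sph^n$ and a concave, uniformly elliptic, symmetric function $f$ such that no conformal metric has Schouten eigenvalues satisfying $f=1$. The metric can be taken arbitrarily close to the round one in $C^\infty$, and $f$ arbitrarily close to a multiple of the trace. This disproves the conjecture of A.~Li and Y.~Y.~Li on the fully nonlinear Yamabe problem.

An indefinite scale derivative of the reduced energy produces two curves of approximate solutions, which concentrate at one point. Since the equation is not variational, each curve carries a drift along itself. We give the two drifts opposite signs, so that the solution expected from degree theory is lost at that point.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
We study existence for fully nonlinear curvature equations in a conformal class. We show that, for an equation which is not variational, the perturbations known to destroy compactness can also destroy existence.

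Let $(M^n,g)$ be a closed Riemannian manifold with $n\ge3$. We write $A_g$ for its Schouten tensor, $\mathring A_g$ for the trace-free part, and $\Lambda(A_g)\in\R^n$ for the eigenvalues. Consider pairs $(f,\Gamma)$ with the following properties.
\begin{enumerate}
\item[(F1)] $\Gamma$ is an open convex symmetric cone which contains the positive cone and is contained in $\{\sum\Lambda_i>0\}$.
\item[(F2)] $f\in C^\infty(\Gamma)\cap C^0(\overline\Gamma)$ is symmetric, concave and homogeneous of degree one. It vanishes on $\partial\Gamma$, and $f$ and all $\partial f/\partial\Lambda_i$ are positive in $\Gamma$.
\end{enumerate}
Li--Li \cite[Conjecture 1.1$'$]{LL05} conjectured that, whenever $\Lambda(A_g)\in\Gamma$ on $M$, some smooth metric $\hat g$ conformal to $g$ satisfies
\begin{equation}\label{eq:FY}
f(\Lambda(A_{\hat g}))=1,\qquad\Lambda(A_{\hat g})\in\Gamma.
\end{equation}
The question appears in exactly this form as \cite[Problem 1.1]{LN}.

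When $f$ is the trace, this is the positive case of the Yamabe problem, solved by Yamabe, Trudinger, Aubin and Schoen; see \cite{LP}. For $f=\sigma_k^{1/k}$ it is the $\sigma_k$-Yamabe problem of Viaclovsky \cite{V}. Li--Li \cite{LL05} proved the conjecture on locally conformally flat manifolds; see also Guan--Wang \cite{GW}. On general manifolds, the case $k=2$ is due to Chang--Gursky--Yang \cite{CGY}, Ge--Wang \cite{GeW} and Sheng--Trudinger--Wang \cite{STW}, and the case $k>n/2$ to Gursky--Viaclovsky \cite{GV}. Li--Nguyen \cite{LN} treated all cones with $(-1,1,\dots,1)\notin\Gamma$, which includes $k=n/2$.

In general \eqref{eq:FY} has no variational formulation, and the approach proposed in \cite{LL05} is to combine compactness with degree theory. Compactness is now known to fail in high dimensions. For the Yamabe equation it holds when $n\le24$ by Khuri--Marques--Schoen \cite{KMS}, and fails when $n\ge25$ by Brendle \cite{B} and Brendle--Marques \cite{BM}. Gong--Kim--Wei \cite{GKW,GKW2} found the corresponding thresholds for the $Q$-curvatures of all orders, and Deng--Lu--Wei \cite{DLW} constructed blow-up for $\sigma_2$. All these equations are variational, and the examples have many solutions. Our main result is an example with none.

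Let $g_c$ be the unit round metric.

\begin{maintheorem}\label{thm:main}
Let $n\ge201$ be odd. There is a smooth trace-free $g_c$-self-adjoint endomorphism field $h$ on $\Sph^n$ such that, for every sufficiently small $\eps>0$, no smooth metric $\hat g$ conformal to $g_\eps:=g_c\exp(\eps^2h)$ satisfies
\begin{equation}\label{eq:main}
\frac{R_{\hat g}}{n(n-1)}=1+\eps\Bigl(\sqrt{\eps^4+|\mathring A_{\hat g}|_{\hat g}^2}-\eps^2\Bigr).
\end{equation}
Equation \eqref{eq:main} is \eqref{eq:FY} for a pair $(f_\eps,\Gamma_\eps)$ which satisfies {\rm(F1)}, {\rm(F2)}, $\partial f_\eps/\partial\Lambda_i=2/n+O(\eps)$ and $\Lambda(A_{g_\eps})\in\Gamma_\eps$. In particular, the conjecture of Li--Li is false.
\end{maintheorem}

The unit round metrics $g_\xi$ conformal to $g_c$ are parametrized by $\xi\in\Hy^{n+1}$. A bounded sequence of solutions of \eqref{eq:main} with $\eps\to0$ can accumulate only at a zero of a one-form $V_h$ on $\Hy^{n+1}$, defined in \eqref{eq:VF}. If the linearized Weyl tensor $W[h]$ has no zero, then $V_h$ points inward near infinity, so it vanishes somewhere. The second result shows that one zero of $W[h]$ is enough to avoid this.

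\begin{maintheorem}\label{thm:form}
The field $h$ in Theorem \ref{thm:main} can be chosen so that $W[h]$ vanishes at exactly one point and $V_h$ has no zero in $\Hy^{n+1}$.
\end{maintheorem}

\begin{remark}
We have not optimized the bound $201$. The parity of $n$ is used to obtain a homogeneous non-round deformation of $\Sph^{n-2}$. Theorem \ref{thm:main} does not decide the $\sigma_k$-Yamabe problem, but it shows that a general existence proof for $\sigma_k$ must use more than (F1) and (F2).
\end{remark}

\begin{question}
What is the least dimension in which the conjecture fails?
\end{question}

\medskip
\noindent\textbf{Novelty of the paper.}
The reduction to $\Hy^{n+1}$ near the round metric follows Ambrosetti--Malchiodi \cite{AM}, and the polynomial perturbations generated by a Weyl tensor come from \cite{B,BM}. Our starting point is the formulation in \cite{GKW}, where blow-up is traced to the indefiniteness of the scale derivative of a quadratic energy on these polynomials. Here the energy is the $L^2$ norm of $W[h]$. Its indefiniteness gives two critical scales. We extend the perturbation along a line, so that the two scales become two curves in $\Hy^{n+1}$, and we let both scales tend to zero at one point of the line.

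The first difficulty is to remove the zeros on these curves. For a variational equation, the component of $V_h$ along the line vanishes when $h$ is translation invariant. For \eqref{eq:main} it does not. We call it the \emph{drift}, and we construct holomorphic tensors for which it has a pointwise sign formula. With them we make the drift positive on one curve and negative on the other.

The second difficulty is smoothness. The drift created in the core of a bubble is quartic in $h$. It is too weak to compete with the variation of the energy if the curves are to reach scale zero in finite length. Near the endpoint we therefore use terms of degree close to $n$. They are negligible in the core, but they create a much larger drift in the neck, where \eqref{eq:main} is far from linear.

The third difficulty is that every solution must be excluded. By convexity, all nonlinear terms in the equation around a given bubble have one sign. This bounds the interaction of that bubble with the rest of the solution and confines it to the two curves. The curves are so short that two bubbles on them would violate the bound.

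\medskip
\noindent\textbf{Organization of the paper.}
Section \ref{sec:prelim} contains the linear theory. Section \ref{sec:axis} computes the energy and the drift, and Section \ref{sec:construction} constructs $h$. Section \ref{sec:form} shows that $V_h$ has no zero, Section \ref{sec:blowup} excludes blow-up, and Section \ref{sec:proofs} concludes.

\section{Preliminaries}\label{sec:prelim}
Throughout, $n=2m+1\ge201$, $t:=\eps^2$, and $\Psi(E):=\sqrt{1+|E|^2}-1$. The gradient and Hessian of $\Psi$ are bounded, and
\begin{equation}\label{eq:Psi}
0\le\Psi(E)\le\min\{|E|,|E|^2\},\qquad\Psi(E)=\tfrac12|E|^2-\tfrac18|E|^4+O(|E|^6).
\end{equation}
We omit the indices of sequences and pass to subsequences freely.

\subsection{The operator}
Let $\bar\Lambda:=\frac2n\sum\Lambda_i$ and let $\mathring\Lambda$ be the trace-free part of $\Lambda$. We set
\begin{equation}\label{eq:f}
\Gamma_\eps:=\{\bar\Lambda>\eps|\mathring\Lambda|\},\qquad
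f_\eps:=\frac{(1-\eps^3)\bar\Lambda-\eps\bigl(\eps^4\bar\Lambda^2+(1-2\eps^3)|\mathring\Lambda|^2\bigr)^{1/2}}{1-2\eps^3}.
\end{equation}
This is a linear function minus a Euclidean norm of size $O(\eps)$. It is also the smaller root of
\[
(1-2\eps^3)f^2-2(1-\eps^3)\bar\Lambda f+\bar\Lambda^2-\eps^2|\mathring\Lambda|^2=0.
\]
Hence (F1), (F2) and $\partial f_\eps/\partial\Lambda_i=2/n+O(\eps)$ hold for small $\eps$. The number $1$ is a root exactly when $(\bar\Lambda-1+\eps^3)^2=\eps^6+\eps^2|\mathring\Lambda|^2$, and it is the smaller root on the sheet $\bar\Lambda\ge1$. Thus \eqref{eq:FY} for $(f_\eps,\Gamma_\eps)$ is \eqref{eq:main}.

\subsection{Weighted estimates and the reduced one-form}
In a stereographic chart, $\xi=(x_0,\lambda)$ and $g_\xi=\Omega_\xi^2|dx|^2$, where $\Omega_\xi=2\lambda/(\lambda^2+|x-x_0|^2)$. We identify a tangent vector at $\xi$ with the corresponding derivative $\zeta$ of $\log\Omega_\xi$. These functions are the first harmonics of $g_\xi$, and $\nabla^2\zeta=-\zeta g_\xi$. Norms, derivatives and integrals refer to $g_\xi$ unless another metric is named.

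Let $\Sigma\subset\Sph^n$ consist of one or two points and let $\sigma:=\sigma_0+\operatorname{dist}(\cdot,\Sigma)$ with $0\le\sigma_0\le1$. A \emph{weight} is a function $\fw=\sum_{j=1}^{n-3}c_j\sigma^{-j}$ with $c_j\ge0$. We write $Y=O_k(w)$ if $\sigma^j|\nabla^jY|\le Cw$ for $j\le k$, in the sense of $L^q$ averages over the balls $B(x,\sigma(x)/10)$, for every finite $q$. Only finitely many exponents are ever needed. By H\"older's inequality, such bounds can be multiplied and integrated like pointwise bounds. The bounds for the field $h$ itself will always hold pointwise.

We fix a nonzero cutoff $\chi\ge0$ on the unit sphere, supported away from $\Sigma$.

\begin{lemma}\label{lem:linear}
If $G=O_0(\sigma^{-2}\fw)$, there are a unique $Y=O_2(\fw)$ and a unique first harmonic $\zeta$ such that $(\Delta+n)Y=G+\chi\zeta$ and $\chi Y$ is orthogonal to the first harmonics. The constants do not depend on $\sigma$ or $\fw$.
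\end{lemma}
\begin{proof}
For $0<j<n-2$ we have $\int d(x,x')^{2-n}\sigma(x')^{-j-2}\,dx'\le C\sigma(x)^{-j}$. Existence follows from the Green representation and interior $W^{2,q}$ estimates. If $(\Delta+n)Y=\chi\zeta$ off $\Sigma$ and $\int\sigma^{-2}|Y|<\infty$, a cutoff argument extends the equation across $\Sigma$. Then $\zeta=0$ and $Y$ is a first harmonic, which gives uniqueness.
\end{proof}

A \emph{perturbation} is a trace-free self-adjoint endomorphism field. This notion is conformally invariant. For a perturbation $h=O_2(\fw)$, the function $\dv\dv h$ is orthogonal to the first harmonics. Hence there is a \emph{scalar correction} $\psi=O_2(\fw)$ with $2(n-1)(\Delta+n)\psi=\dv\dv h$. The scalar curvature of $e^{2t\psi}g_\xi\exp(th)$ is then stationary at $t=0$. Let $E_\xi[h]$ and $W[h]$ be the first variations of its trace-free Schouten tensor and its Weyl tensor. Both vanish when $h$ is the trace-free part of a Lie derivative of the metric.

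By Lemma \ref{lem:linear}, $E_\xi[h]=O_0(\sigma^{-2}\fw)$. Moreover, local $C^2$ convergence of $h$ under a uniform weighted bound implies local $L^q$ convergence of $E_\xi[h]$. We define
\begin{equation}\label{eq:VF}
V_h(\xi)\zeta:=\int\zeta\,\Psi(E_\xi[h]),\qquad F_h(\xi):=\int|W[h]|^2.
\end{equation}
The next lemma is a linearized Kazdan--Warner identity for the Gauss--Bonnet curvature; compare \cite{GO}.

\begin{lemma}\label{lem:GB}
If $h=O_2(\sigma^{-8})$, then $\int\zeta|E_\xi[h]|^2=c_n\,dF_h(\xi)\zeta$ with $c_n>0$.
\end{lemma}
\begin{proof}
Put $k=h+2\psi g$, $g=g_\xi$, and let $\wedge$ denote the Kulkarni--Nomizu product. The variation of $\operatorname{Rm}-\frac12g\wedge g$ in the direction $k$ is $\mathcal R=W+E\wedge g$. By the Bianchi identities, $\mathcal P=W-(n-3)E\wedge g$ is divergence-free. Also
\[
|W|^2-4(n-2)(n-3)|E|^2=\langle\mathcal P,\mathcal R\rangle=-2\mathcal P^{abcd}(\nabla_a\nabla_ck_{bd}+g_{ac}k_{bd}).
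\]
We multiply by $\zeta$ and integrate by parts twice. The result is zero because $\nabla^2\zeta=-\zeta g$, and a cutoff near $\Sigma$ contributes $O(\sigma^{n-20})$. Finally, $|W|^2dv$ is proportional to $\Omega_\xi^{n-4}$, so $(n-4)\int\zeta|W|^2=dF_h\,\zeta$.
\end{proof}

\section{The energy and the drift of perturbations with an axis}\label{sec:axis}
We use two models of the sphere, with $z\in\mathbb C^m$ and $r:=|z|$. The \emph{Euclidean model} is $\R^n=\{x=(\tau,z)\}$, and there $y:=r^2$. The \emph{cylindrical model} is $\R\times\Sph^{n-1}=\{(\tau,(\cos\theta,z))\}$, and there $r=\sin\theta$ and $y:=2-2\cos\theta$. Its two ends are the \emph{poles}. In both cases the model metric is $r^2g_0$, where $g_0$ is the product metric on $\Hy^2\times\Sph^{n-2}$, and $X:=\partial_\tau$ is a Killing field.

We have $g_\xi=v^{-2}g_0$ with
\begin{equation}\label{eq:v}
v=\cosh\vartheta\cosh d_{\Hy^2}(o,\cdot)-\sinh\vartheta\,\langle z_0,z/r\rangle,
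\end{equation}
where $o\in\Hy^2$, $\vartheta\ge0$ and $|z_0|=1$. We call $\xi$ \emph{axial} if $\vartheta=0$. Translation of $\xi$ in $\tau$ corresponds to $\zeta_X:=X\log v$.

\subsection{The basic tensors}
Let $(j_1,j_2,j_3):=(4,n-9,n-3)$ and $\varpi_k:=z_{2k-1}dz_{2k}-z_{2k}dz_{2k-1}$. We define
\begin{gather*}
T:=(iz)^\flat\otimes(iz)^\flat-\frac{r^2}{n-2}(|dz|^2-dr^2),\qquad
S_k:=\operatorname{Re}\bigl(z_{2k-1}^{j_k-2}\varpi_k\otimes\varpi_k\bigr),\\
\beta_k:=\operatorname{Re}\bigl(z_{2k-1}^{j_k-1}z_{2k}\varpi_k\bigr),\qquad
B_k:=d\tau\otimes\beta_k+\beta_k\otimes d\tau.
\end{gather*}
Using the model metric, we regard $T,S_k,B_k$ as perturbations. Their coefficients have degrees $2,j_k,j_k+1$. All are invariant under $z\mapsto-z$, and $T$ is invariant under $U(m)$. A hat denotes restriction to $\Sph^{n-2}$. Thus, with respect to $g_0$, the perturbations $T$ and $S_k$ are $r^2\hat T$ and $r^{j_k}\hat S_k$.

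On $\mathbb C^m$, the tensors $T,S_k,\beta_k$ are harmonic, divergence-free and tangent to spheres, and $T,S_k$ are trace-free. Hence $\hat\beta_k$ is coclosed, and $\hat T,\hat S_k$ are transverse-traceless eigentensors of $\nabla^*\nabla+2$. The eigenvalue is $j(j+n-3)$, with $j=2$ and $j=j_k$ respectively. Let $C_k$ be the Lie derivative of the metric of $\Sph^{n-2}$ along $\hat\beta_k$.

\begin{lemma}\label{lem:algebra}
Pointwise, $\hat T$ is orthogonal to $\hat S_k$ and $C_k$, and so is $\hat S_l$ for $l\ne k$. Moreover, $\hat S_k(\nabla|\hat S_l|^2,\hat\beta_k)$ vanishes for $l\ne k$ and is negative almost everywhere for $l=k$.
\end{lemma}
\begin{proof}
The assertions for $l\ne k$ hold because different coordinates are involved. The assertions for $\hat T$ hold because $S_k$ and $\nabla\beta_k$ vanish on $(iz,iz)$. For the last one take $k=1$, $j=j_1$ and $Z=|z_1|^2+|z_2|^2$; the other cases are identical. Then $|S_1|^2=2|z_1|^{2j-4}Z^2$. Since $\varpi_1(\nabla\,\cdot)=2(z_1\partial_{\bar z_2}-z_2\partial_{\bar z_1})$ annihilates $Z$, and $\varpi_1(\beta_1)=Z\bar z_1^{j-1}\bar z_2$, we obtain
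\[
S_1(\nabla|S_1|^2,\beta_1)=-4(j-2)Z^3|z_1|^{4j-8}|z_2|^2.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:Wlower}
For a function $\phi$ on $\Hy^2$, one has $|W[\phi\hat T]|_{g_0}\ge c(|\phi|+|d\phi|_{g_0})$.
\end{lemma}
\begin{proof}
Take $e,e'\in\mathbb C^m$ such that $z,e,e'$ are Hermitian orthonormal, and let $Y$ be tangent to $\Hy^2$. On $(e,ie,e',ie')$ and on $(Y,iz,e,ie)$ the variations of the Weyl and Riemann tensors agree. They equal $\pm2\phi$ and $\pm Y\phi$, respectively.
\end{proof}

Let $\xi$ be axial, so that $\nabla^2v=vg_{\Hy^2}$. For $\phi$ on $\Hy^2$ we put
\[
L_j\phi:=\frac{-\Delta_{\Hy^2}\phi+j(j+n-3)\phi}{2(n-2)}+\frac12\langle d\log v,d\phi\rangle_{\Hy^2}.
\]
We linearize the identity $A_{v^{-2}g}=A_g+v^{-1}\nabla_g^2v-\frac12v^{-2}|dv|_g^2g$ at $g_0$. The tensors $\phi\hat T$, $\phi\hat S_k$ and $b(y)B_k$ are divergence-free for $g_0$, trace-free on each factor, and zero on $T\Hy^2\times T\Hy^2$. Their scalar corrections therefore vanish. As covariant tensors,
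\begin{equation}\label{eq:E}
\begin{gathered}
E_\xi[\phi\hat T]=(L_2\phi)\hat T,\qquad E_\xi[\phi\hat S_k]=(L_{j_k}\phi)\hat S_k,\\
E_\xi[b(y)B_k]=-\tfrac12r^{j_k+2}\,b\,\zeta_XC_k+(\text{mixed components}).
\end{gathered}
\end{equation}
In both models $\Delta_{\Hy^2}r^j\le j(j-1)r^j$, $|dr^j|\le jr^j$ and $|d\log v|<1$, so $L_jr^j>0$. The formulas also apply to the flat metrics $g^\upsilon:=4\upsilon^2|x|^{-4}|dx|^2$. For these, $v=|x|^2/(2\upsilon r)$ and $L_jr^j=jr^{j+2}/|x|^2$.

\subsection{The energy}
\begin{lemma}\label{lem:axis}
If $h=\phi\hat T=O_2(\sigma^{-8})$ is not zero, then $\partial_\vartheta F_h\le-c\vartheta$ with $c>0$, locally uniformly in $\xi$.
\end{lemma}
\begin{proof}
The function $|W[h]|_{g_0}^2$ is constant on each $\Sph^{n-2}$. By \eqref{eq:v}, the mean of $v^{4-n}$ over this sphere is $(1+\cosh^2\vartheta\sinh^2d)^{(4-n)/2}G(\varrho)$, where $\tanh\varrho=\tanh\vartheta/\cosh d$. Here $G(\varrho)$ is the mean of $(\cosh\varrho-\sinh\varrho\,\langle z_0,\cdot\rangle)^{4-n}$. It is a positive radial solution of $\Delta G=-2(n-4)G$ on $\Hy^{n-1}$. Thus $G''(0)<0$ and $G'(\varrho)<0$ for $\varrho>0$, and the claim follows.
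\end{proof}

\begin{lemma}\label{lem:matrix}
Let $H=(p_0+p_3y^3)T$ in the Euclidean model. At axial points of scale $\lambda$,
\[
\lambda\partial_\lambda F_H=M_{22}p_0^2\lambda^4+2M_{28}p_0p_3\lambda^{10}+M_{88}p_3^2\lambda^{16},
\]
where all $M_{ij}$ are positive and $M_{28}^2>M_{22}M_{88}$.
\end{lemma}
\begin{proof}
By homogeneity we take $\xi=(0,1)$ and put $Q=1+|x|^2$. Then $L_2r^j=r^j(a_j+jr^2/Q)$ with $a_j=-(j-2)(j+n-1)/(2(n-2))$. By Lemma \ref{lem:GB} and \eqref{eq:E}, up to a common positive factor,
\[
M_{ij}=\int_{\R^n}\Bigl(1-\frac2Q\Bigr)r^{i+j-4}\Bigl(a_i+\frac{ir^2}Q\Bigr)\Bigl(a_j+\frac{jr^2}Q\Bigr)Q^{4-n}\,dx.
\]
With another common factor, $\int(1-2/Q)r^{2k}Q^{-l}dx$ equals $(n+2k-l)\Gamma(\frac{n-1}2+k)\Gamma(l-k-\frac n2)/\Gamma(l+1)$. Writing $w=(n+7)/2$, we find that $M_{22},M_{28},M_{88}$ are proportional to
\begin{gather*}
24\,\Gamma(w-2)\Gamma(\tfrac n2-4),\qquad60\,\Gamma(w+1)\Gamma(\tfrac n2-7),\\
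96\,\Gamma(w+2)\Gamma(\tfrac n2-10)\Bigl(w^2+26w+72-\frac{6w^2}{n-2}\Bigr).
\end{gather*}
Therefore, for $n\ge201$,
\[
\frac{M_{28}^2}{M_{22}M_{88}}\ge\frac{25}{16}\cdot\frac{w(w-1)(w-2)}{(w+1)(w^2+26w+72)}\cdot\frac{(n-16)(n-18)(n-20)}{(n-10)(n-12)(n-14)}\ge\frac{25}{16}\cdot\frac34\cdot\frac9{10}>1.\qedhere
\]
\end{proof}

\subsection{The drift}
\begin{lemma}\label{lem:drift}
Let $H=p(y)T+\sum_k(s_kS_k+\kappa\,b_k(y)B_k)$ with constants $s_k\ge0$. Let $g=v^{-2}g_0$ be an axial round metric or one of the metrics $g^\upsilon$, and let $E$ be given by \eqref{eq:E}. Provided the integrals converge, $\int\zeta_X\Phi(|E|^2_g)\,dv_g$ is odd in $\kappa$. Its derivative at $\kappa=0$ is
\[
2\sum_ks_k^3\int v^{8-n}\zeta_X^2\,(L_{j_k}r^{j_k})^3\,r^{j_k+2}\,b_k\,\Phi''(|E|_g^2)\,\hat S_k(\nabla|\hat S_k|^2,\hat\beta_k)\,dv_{g_0}.
\]
If $\Phi''<0$, the $k$-th integral is thus the integral of $b_k$ against a positive measure.
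\end{lemma}
\begin{proof}
The reflection in $\tau$ that preserves $v$ reverses $\zeta_X$ and $B_k$, which proves oddness. By \eqref{eq:E} and Lemma \ref{lem:algebra}, the derivative is
\[
-\sum_ks_k\int v^{4-n}\zeta_X^2(L_{j_k}r^{j_k})r^{j_k+2}b_k\,\Phi'(|E|_g^2)\langle\hat S_k,C_k\rangle\,dv_{g_0}.
\]
On each $\Sph^{n-2}$ we have $\int\Phi'\langle\hat S_k,C_k\rangle=-2\int\hat S_k(\nabla\Phi',\hat\beta_k)$. There $|E|_g^2$ is a constant plus $v^4\sum_ls_l^2(L_{j_l}r^{j_l})^2|\hat S_l|^2$, and Lemma \ref{lem:algebra} gives the formula.
\end{proof}

We shall use $\Phi(|E|^2)=\Psi(E)$ and $\Phi(|E|^2)=-\frac18|E|^4$. Both have $\Phi''<0$.

\section{Construction of the perturbation}\label{sec:construction}
\subsection{The path of profiles}
The positive constants $b_1,b_2,\ell_0,N_0,\kappa_1,\kappa_2$ and a bump function $\phi_0(\theta)\ge0$ will be fixed in Proposition \ref{prop:constants}. For now, $\ell_0$ and $\kappa_1$ are small, $\kappa_2\le1$, $\kappa_2^3b_2^4\le1$, and $\phi_0$ is supported in $0<\theta<\ell_0/2$. For $\gamma\in[0,1]$ we set
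\begin{align*}
P_\ell&:=(y^3-\ell^6)T+\gamma\kappa_1\bigl[\ell^4S_1+\kappa_2\ell(b_1\ell^2-y)B_1\bigr],\\
Q_\rho&:=y^{\frac{n-11}2}(\rho^4+\kappa_2y^2)T+\kappa_1\bigl[\rho^4S_2+\kappa_2\rho(b_2\rho^2-y)B_2\bigr],\\
Z&:=y^{\frac{n-5}2}T+\kappa_1\bigl[S_3-\kappa_2B_3\bigr].
\end{align*}
In the Euclidean model, $P_\ell$ is homogeneous of degree $8$ in $(\ell,z)$, and $Q_\rho$ of degree $n-5$ in $(\rho,z)$. The tensor $P_\ell$ creates the two critical scales and the drift in the core. The tensor $Q_\rho$ creates the drift in the neck, and $Z$ the drift at scale one.

A \emph{profile} is a $\tau$-independent perturbation of the cylinder. We consider
\[
H=\mu P_\ell+\nu Q_\rho+Z-N\phi_0T.
\]
Let $K>n$ be the odd integer for which
\begin{equation}\label{eq:K}
\iota:=\tfrac n2(6n-25)-8(6n-13)-2K\in(0,4).
\end{equation}
For a small $\alpha>0$, put $s_0:=\alpha^n$ and $\delta:=\alpha^3$. We move $H$ through five stages, with $N=0$ after the first.
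\begin{enumerate}
\item[(I)] $\mu=\gamma=1$, $\ell=\ell_0$, $\nu=0$, and $N$ decreases from $N_0$ to $0$. The initial profile is called $H_-$.
\item[(II)] $\mu=\gamma=1$, $\rho=s_0^6$, $\ell^2$ decreases to $\alpha s_0^{6n-13}$, and $\nu$ increases to $s_0^5$.
\item[(III)] $\mu$ decreases to $s_0^K$, and then $\gamma$ decreases to $0$. In this stage we put $s:=s_0$.
\item[(IV)] $\gamma=0$, and $s$ decreases from $s_0$ to $-s_0$, with
\begin{equation}\label{eq:germ}
\mu=s^K,\qquad\ell^2=\alpha s^{6n-13},\qquad\nu=s^5,\qquad\rho=s^6.
\end{equation}
Only $\ell^6$ occurs here, so $H$ is polynomial in $s$, and $\ell^6<0$ for $s<0$.
\item[(V)] $H$ moves along a segment to $H_+:=Z-\ell_0^6T$.
\end{enumerate}
We parametrize this path smoothly by $\tau$. Stage IV occupies $|\tau|\le2$, with $s=-s_0\chi_0(\tau/s_0)$. Here $\chi_0$ is a fixed odd nondecreasing function, equal to the identity near $0$ and to $1$ on $[2,\infty)$. Stages II, III and V are run so slowly that the first three derivatives of all coefficients are at most $s_0^{n^3}$. Stage I is a fixed function of $\delta\tau$, up to translation. In these five stages we set $h:=aH_\tau$ with $a:=\alpha$.

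Let $p(y)=\sum p_ky^k$ be the coefficient of $T$ in $H_\tau$, without the bump, and put $\sw_\tau(R):=\sum|p_k|R^{2k+2}$.

\begin{lemma}\label{lem:size}
Let $\tau_0$ lie in Stages I--V. In the cylindrical metric, uniformly in $\alpha$,
\begin{gather}
R^k|\nabla^kh|\le Ca\,\sw_{\tau_0}(R)\quad\text{on }\{|\tau-\tau_0|\le R,\ \theta\le R\},\qquad k\le3,\ 0<R\le\pi,\label{eq:upper}\\
|W[h]|(\tau_0,\theta,\cdot)\ge ca\,\theta^{-2}\sw_{\tau_0}(\theta).\label{eq:lower}
\end{gather}
\end{lemma}
\begin{proof}
By Young's inequality, the terms in square brackets are bounded by $C\kappa_1\sw$. Only the $\tau$-dependence in Stage IV needs comment. For $R\le|s|/2$, the coefficients change by bounded factors, and each derivative costs a factor $C/|s|$. For $R\ge|s|/2$, every term that contains $s$ has degree at least $5$ in $s$ and at least $n$ in $(s,z)$. It therefore contributes $O(R^n)$, whereas $\sw\ge R^{n-3}$. This proves \eqref{eq:upper}.

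In every stage, the negative coefficients of $p$ precede the positive ones. For a suitable half-integer $k_0$, we thus have $yp'-k_0p\ge\frac12\sum|p_k|y^k$. For $y\ge2$ we have $p\ge\frac12\sum|p_k|y^k$, since the negative coefficients are small. On the support of $\phi_0$ we have $p\le-c\ell_0^6$. Lemma \ref{lem:Wlower} now gives \eqref{eq:lower} for the multiple of $T$. The other terms are absorbed when $\kappa_1$ is small.
\end{proof}

It remains to close the two ends. We write $h=a(\tau)H_\tau$ and $\omega:=a'/a$. Going left from Stage I, we first keep $H=H_-$ and let $\omega$ rise monotonically from $0$ to $2$. The proof of \eqref{eq:lower} gives $|W[h]|\ge ca$ there. We then keep $\omega=2$ and deform $H_-$ to $T$ through profiles $H$ for which $W[e^{2\tau}H]$ has no zero. A generic path has this property by Thom's jet transversality theorem. Indeed, $W[e^{2\tau}H]$ is a linear function of the $2$-jet of $H$ of constant rank greater than $n$, and $[0,1]\times\Sph^{n-1}$ has dimension $n$.

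To the right of Stage V we do the same with $H_+$, and $\omega$ falls from $0$ to $-2$. On both ends, $\omega$ and $H$ are fixed functions of $\delta\tau$ up to translation. Hence $|W[h]|\ge ca$ and $|\nabla^kh|\le Ca$ on the ends, and there we put $\sw(R):=R^2+R^{n-3}$. On the whole cylinder,
\begin{equation}\label{eq:slow}
|\omega|\le2,\qquad\|\omega'\|_{C^1}+\|\partial_\tau H_\tau\|_{C^2}\le C\delta.
\end{equation}
Near each pole, $h$ is a multiple of $e^{\pm2\tau}T$, which is the polynomial $T$ in a stereographic chart. Thus $h$ is smooth on $\Sph^n$. By \eqref{eq:lower}, $W[h]$ vanishes only at $x_*:=\{\tau=0,\theta=0\}$.

\subsection{Limits at small scales}
Write $g_\xi=\Omega^2g_{\rm cyl}$. The \emph{center} $(\tau_0,\theta_0,\cdot)$ of $\xi$ is a maximum point of $\Omega$, and the \emph{scale} is $\lambda:=2/\max\Omega$. Until Section \ref{sec:blowup}, $\sigma$ is the $g_\xi$-distance to the poles. At cylindrical distance $d$ from the center, $R:=\lambda/\sigma$ is comparable to $\lambda+d$ if $d\le1$, and to $e^d$ otherwise.

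We call a polynomial perturbation $H$ of $\R^n$ \emph{balanced} if, at $\xi=(0,1)$, we have $E_\xi[H]\in L^2$ and there is $c\ge0$ such that
\[
\int\zeta|E_\xi[H]|^2+c\,\zeta(\infty)=0\qquad\text{for all }\zeta.
\]
For $\deg H\le8$, Lemma \ref{lem:GB} shows that this means $dF_H=-c'\,d\log\lambda$ at $\xi$, with $c'\ge0$.

We call a sequence with $\lambda\to0$ \emph{tubular} if the following hold. The center lies in Stages II--IV with $\ell^2>0$ and $\theta_0=O(\ell)$. The ratio $\lambda/\ell$ tends to some $\upsilon\in(0,\infty)$. After rescaling by $\ell$, the field $h/(\alpha\mu\ell^8)$ tends to the Euclidean $P_1$. The rescaled points $\xi$ then converge to a point $\xi_\infty$ of scale $\upsilon$.

\begin{lemma}\label{lem:limits}
Let $\lambda\to0$, with $\alpha$ fixed or varying. After subtracting the trace-free part of a Lie derivative from $h$, there is a weight $\fh=\sum_{j\ge2}c_j\sigma^{-j}$ with $c_j\le C\lambda^j$ and $h=O_3(\fh)$. With $\eta:=\sum c_j$, the field $h/\eta$ converges to a polynomial $H$ after rescaling by $\lambda$ about the center. If $H$ is balanced, then nothing was subtracted and the sequence is tubular.
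\end{lemma}
\begin{proof}
Put $l:=\min\{\theta_0,1\}$ in Stages I--V and $l:=1$ on the ends. We evaluate $a$ and $\sw$ at $\tau_0$.

Suppose that $\lambda/l\to0$. The affine part of $h$ at the center is the trace-free Lie derivative along a quadratic vector field. We cut this field off at radius $l$ and subtract. By \eqref{eq:upper} and \eqref{eq:slow}, we may take $\fh=a\sw(l)l^{-2}R^2+a\sw(R)$. The limit $H$ is quadratic, and $W[H]\ne0$ by \eqref{eq:lower}. Hence $F_H=c\lambda^4$ with $c>0$, and $H$ is not balanced.

Otherwise $\theta_0=O(\lambda)$, and we take $\fh=a\sw(R)$. The limit $H$ does not depend on $\tau$. In Stage IV this holds because either $\lambda/|s|\to0$, or all terms containing $s$ are $O(\lambda^n)$ and disappear in the limit.

Suppose that $j:=\deg H>8$, so that $j\ge n-9$. Each bracketed term is dominated by the multiples of $T$ that accompany it. The top-degree part of $H$ is therefore $cr^{j-2}T+c'S_k$ with $c\ne0$. By \eqref{eq:E}, it contributes to $E$ a nonzero term of exact order $\sigma^{-j-2}$. The rest contributes $O_0(\sigma^{-j-1})$. Since $2j+4>n$, we get $E\notin L^2$.

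Thus a balanced $H$ is a translate of $(p_0+p_3y^3)T$, plus terms in $S_1$ and $B_1$ which can occur only if $p_0p_3<0$. Assume $p_0p_3\ge0$. Off the axis we have $\partial_\vartheta F_H<0$ by Lemma \ref{lem:axis}, and $\partial_\vartheta\log\lambda<0$. On the axis we have $\partial_\lambda F_H>0$ by Lemma \ref{lem:matrix}. Neither is compatible with balance. Hence $p_0p_3<0$, and the sequence is tubular.
\end{proof}

\subsection{Choice of the constants}
Let $\mathcal H$ be the set of limits of the profiles of Stages I--V as $\alpha\to0$. It consists of the profiles of Stage I and of
\[
P_\ell+Z\quad(\gamma=1,\ 0<\ell\le\ell_0),\qquad Z+cy^3T\quad(0\le c\le1),\qquad Z-cT\quad(0\le c\le\ell_0^6).
\]
We define the drifts of the core and of the neck by
\[
D_4(H,\xi):=-\frac18\int\zeta_X|E_\xi[H]|^4,\qquad
D_\infty(\upsilon):=\int_{\R^n}\zeta_X\Psi(E)\,dv_{g^\upsilon}.
\]
In $D_\infty$, the tensor $E$ is given by \eqref{eq:E} for $Q_1$ and $g^\upsilon$, and its norm is taken in $g^\upsilon$. This integral converges by \eqref{eq:Psi}, because the degrees in $Q_1$ lie between $n-9$ and $n-5$.

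\begin{proposition}\label{prop:constants}
The constants can be chosen, independently of $\alpha$, with the following properties.
\begin{enumerate}
\item[(a)] For $\gamma\in[0,1]$, every critical point $\xi$ of the Euclidean $F_{P_1}$ is axial, and its scale $\upsilon$ satisfies $D_\infty(\upsilon)\ne0$. If $\gamma=1$, then $D_4(P_1,\xi)D_\infty(\upsilon)>0$.
\item[(b)] If $H\in\mathcal H$ and $\xi$ is a critical point of $F_H$, then $D_4(H,\xi)\ne0$. This number is positive for $H=H_-$ and negative for $H=H_+$.
\end{enumerate}
\end{proposition}
\begin{proof}
On the cylinder we describe an axial point by the $\theta$-coordinate $\bar\theta\in(0,\pi)$ of $o$. Its scale is asymptotic to $\bar\theta$ as $\bar\theta\to0$.

\emph{Step 1: $b_1$ and $\ell_0$.}
Take $\kappa_1=0$. By Lemma \ref{lem:matrix}, there is an interval $I=[\upsilon_-,\upsilon_+]$ on which $\partial_\lambda F_{P_1}<0$. By dominated convergence, for small $\ell_0$,
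\begin{equation}\label{eq:band}
\partial_{\bar\theta}F_H<0\quad\text{for }\bar\theta\in\ell I
\end{equation}
when $H=P_\ell+Z$ and $\ell\le\ell_0$. We fix $\upsilon_0$ in the interior of $I$.

For $\kappa_1>0$ and $H=P_\ell+Z-N\phi_0T$, Lemma \ref{lem:drift} gives
\begin{equation}\label{eq:lindrift}
\kappa_1^{-4}\,\partial_{\kappa_2}D_4\big|_{\kappa_2=0}=\ell^{13}\bigl(b_1\ell^2k_1(\bar\theta)-k_2(\bar\theta)\bigr)-k_3(\bar\theta).
\end{equation}
The $k_i$ are positive and depend on none of the constants, and $k_2/k_1$ is a weighted mean of $y$. As $\bar\theta\to0$, rescaling gives $k_1\sim c\bar\theta^{16}$ and $k_2/k_1\sim c_*\bar\theta^2$ with $c,c_*>0$. It also gives $k_3=O(\bar\theta^{35})$, since $S_3$ and $B_3$ are $O_2(R^9)$. By the reflection $\theta\mapsto\pi-\theta$, we have $k_2/k_1\to4$ as $\bar\theta\to\pi$.

We set $b_1:=c_*\upsilon_0^2$ and decrease $\ell_0$. Then \eqref{eq:lindrift} is positive for $\bar\theta\le\upsilon_-\ell$ and negative for $\bar\theta\ge\upsilon_+\ell$. For the Euclidean $P_1$, the corresponding quantity has the sign of $\upsilon_0-\upsilon$. For the last two families in $\mathcal H$, it is $-k_3<0$.

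\emph{Step 2: $\phi_0$ and $N_0$.}
Take $\kappa_1=0$ again. Then $F_H(\bar\theta)$ is an integral in $\theta$ of $|W|_{g_0}^2$ against the kernel $k(\bar\theta,\theta)=\int v^{4-n}d\tau$. Where $v^2>(n-3)/(n-5)$, the function $v^{4-n}$ is strictly subharmonic in $o$. Let $\theta_1\ll\ell_0$. For $\theta\le\theta_1$, the kernel is then strictly convex in $\bar\theta\in[\upsilon_-\ell_0,\pi)$. It tends to zero at $\pi$, so $\partial_{\bar\theta}k<0$ there.

We fix $\theta_1$ so small that the contribution of $\{\theta>\theta_1\}$ alone satisfies \eqref{eq:band} for $\ell=\ell_0$. This contribution also has negative derivative near $\bar\theta=\pi$, because $W\ne0$ at $\theta=\pi$. We choose $\phi_0\not\equiv0$ supported in $(0,\theta_1)$. The contribution of $\{\theta\le\theta_1\}$ to $\partial_{\bar\theta}F_H$ is negative on $[\upsilon_-\ell_0,\pi)$. It tends to $-\infty$ locally uniformly as $N\to\infty$. Hence \eqref{eq:band} holds throughout Stage I, and for large $N_0$,
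\begin{equation}\label{eq:left}
\partial_{\bar\theta}F_{H_-}<0\quad\text{on }[\upsilon_-\ell_0,\pi).
\end{equation}

\emph{Step 3: $\kappa_1$.}
The proof of Lemma \ref{lem:limits} applies to the profiles in $\mathcal H$, uniformly in $\kappa_1$ and $\kappa_2$. At a critical point of $F_H$, the measure $|E|^2dv$ has barycenter zero by Lemma \ref{lem:GB}. Testing with a $\zeta$ that is positive at $\infty$ bounds its total mass by $C\eta^2$. Hence every limit polynomial is balanced. Modulo translations, a sequence of critical points therefore either converges or is tubular. In the second case, $\ell^{-16}F_H$ converges after rescaling to $F_{P_1}$ in $C^2_{\rm loc}$. The same proof, with $\sw=R^2+R^8$, shows that the critical points of the Euclidean $F_{P_1}$ remain in a compact set modulo translations.

We can now argue by compactness as $\kappa_1\to0$. By the symmetry $z\mapsto-z$, the derivative $\partial_\vartheta F$ vanishes on the axis, so the inequality of Lemma \ref{lem:axis} is stable under $C^2$ convergence. For small $\kappa_1$ and all $\kappa_2\le1$, every critical point in (a) and (b) is thus axial. It also lies outside $I$ in case (a), and outside the intervals in \eqref{eq:band} and \eqref{eq:left} for the profiles concerned. We fix such a $\kappa_1$.

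\emph{Step 4: $b_2$ and $\kappa_2$.}
At $\kappa_2=0$, the tensor $Q_1$ is homogeneous of degree $n-9$. We apply Lemma \ref{lem:drift} and substitute $x=\upsilon^{2/(n-7)}x'$. The term $\kappa_2y^2$ does not contribute to first order, by oddness. Thus
\[
\lim_{\kappa_2\to0}\kappa_2^{-1}D_\infty(\upsilon)=\upsilon^{c}\bigl(c'b_2-c''\upsilon^{4/(n-7)}\bigr),\qquad c',c''>0,
\]
locally uniformly in $\upsilon$. We choose $b_2$ so that the limit vanishes at $\upsilon_0$.

At every critical point, the limits of $D_\infty/\kappa_2$ and $D_4/\kappa_2$ now have the required signs. Since $\upsilon_0$ is interior to $I$, the compactness of Step 3 shows that these signs persist for small $\kappa_2>0$.
\end{proof}

\section{The reduced one-form}\label{sec:form}
\subsection{The drift along a tubular sequence}
Consider a tubular sequence. Either $\alpha\to0$, or $\alpha$ is fixed, in which case the sequence lies in Stage IV with $s\to0^+$. We may take $\eta=\alpha\mu\ell^8$. In Stages III and IV we put
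\[
\sigma_*:=\frac\ell\rho,\qquad q:=\Bigl(\frac{\sigma_*}\sigma\Bigr)^{n-7}+\Bigl(\frac{\sigma_*}\sigma\Bigr)^{n-1},
\]
so that $\sigma_*^2=\alpha\nu\rho^{n-5}=\alpha s^{6n-25}$. In Stage II we put $\sigma_*=q=0$. In all cases $E_\xi[h]=O_0(\eta\sigma^{-10}+q)$.

When $\mu=s^K$, equation \eqref{eq:K} gives $\eta^2=\alpha^{10-n/2}s^{-\iota}\sigma_*^n$. Since $s\le\alpha^n$ and $\rho/s=s^5$, it follows that
\begin{equation}\label{eq:scales}
\sigma_*^n=o(\eta^2)\ \text{ always},\qquad\eta^3\le\eta^2\ell/s=o(\sigma_*^{n+1})\ \text{ if }\gamma<1.
\end{equation}
We also have $|\ell\zeta_X|\le C(\sigma+\lambda)$ and
\begin{equation}\label{eq:qint}
\int\min\{q,q^2\}\le C\sigma_*^n,\qquad\int(\sigma+\lambda)\min\{q,q^2\}\le C\sigma_*^{n+1}.
\end{equation}

\begin{proposition}\label{prop:tube}
Suppose that $\xi_\infty$ is a critical point of $F_{P_1}$. Let
\begin{equation}\label{eq:remainder}
\tilde E=E_\xi[h]+O_0\bigl(\eta'\sigma^{-26}+o(1)q\bigr),\qquad\eta\eta'=o(\eta^4+\sigma_*^{n+1}).
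\end{equation}
Then $\bigl|\int\ell\zeta_X\Psi(\tilde E)\bigr|\ge c(\eta^4+\sigma_*^{n+1})$ eventually.
\end{proposition}
\begin{proof}
We freeze the parameters at $\tau_0$ and write $h=h_P+h_Q+h'$.

In Stage II we take $h_P=\alpha H_{\tau_0}$ and $h_Q=0$. The choice of speed and \eqref{eq:slow} give $h'=O_2(s_0^{n^3}R^2+\alpha\delta R^{24})$. Here $\alpha\delta\ell^{24}=\alpha\eta^3$.

In Stages III and IV we take $h_P=\alpha\mu P_\ell$ and $h_Q=\alpha\nu Q_\rho$. Then $h'=O_2(s_0^{n^3}R^2+\alpha R^{n-3})$ in Stage III. In Stage IV, the first of these terms occurs only next to Stage III, and the proof of Lemma \ref{lem:size} adds
\[
\frac Rs\,\alpha\mu(\ell^6R^2+R^8)+\frac Rs\,\alpha\nu R^{n-9}(\rho^4+R^4)\le C\eta\frac\ell s\sigma^{-9}+Cs^5\sigma^2q.
\]
Moreover, $\alpha R^{n-3}\le Cs^7\sigma^2q$. Wherever the term $s_0^{n^3}$ occurs, we have $\eta\ge s_0^{2n^2}$. By \eqref{eq:scales}, $E_\xi[h']$ is therefore always a remainder of the type \eqref{eq:remainder}.

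Write $E_P=E_\xi[h_P]$ and $E_Q=E_\xi[h_Q]$. Then $\tilde E=E_1+E_2$, with $E_1=E_P+O_0(\eta'\sigma^{-26})$ and $E_2=E_Q+O_0(o(1)q)$. We have
\[
|\Psi(E_1+E_2)-\Psi(E_1)-\Psi(E_2)|\le C|E_1|\min\{|E_2|,1\}.
\]
Since $\min\{q,1\}\le C(\sigma_*/\sigma)^{n-27}$, the integral of the right side is $O(\eta\sigma_*^{n-27})$. This is $o(\eta^4+\sigma_*^{n+1})$ by Young's inequality, because $n-27>\frac34(n+1)$. Replacing $E_1$ by $E_P$ costs $O(\eta\eta')$. Replacing $E_2$ by $E_Q$ costs $o(\sigma_*^{n+1})$, by \eqref{eq:qint}.

The field $h_P=O_2(\eta\sigma^{-8})$ is independent of $\tau$, so Lemma \ref{lem:GB} gives $\int\zeta_X|E_P|^2=0$ exactly. By \eqref{eq:Psi},
\[
\int\ell\zeta_X\Psi(E_P)=\eta^4\bigl(D_4(P_1,\xi_\infty)+o(1)\bigr).
\]

For $E_Q$ we rescale the cylinder by $\rho$. Then $\sigma_*^{-2}g_\xi\to g^\upsilon$ and $\sigma_*^{-2}h_Q\to Q_1$ on $\R^n\setminus\{0\}$. The scalar correction, divided by $\sigma_*^2$, tends to a $g^\upsilon$-harmonic function bounded by $C(|x|^{n-9}+|x|^{n-5})$. After inversion, this is a harmonic function with a removable singularity which decays at infinity, so it is zero. Hence $E_Q$ converges to the tensor in the definition of $D_\infty$. Dominated convergence gives
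\[
\int\ell\zeta_X\Psi(E_Q)=\sigma_*^{n+1}\bigl(D_\infty(\upsilon)+o(1)\bigr).
\]
If $\gamma=1$, the two drifts have the same sign by Proposition \ref{prop:constants}(a). If $\gamma<1$, the second one dominates by \eqref{eq:scales}.
\end{proof}

\subsection{Absence of zeros}
\begin{proposition}\label{prop:nozero}
For sufficiently small $\alpha$, the form $V_h$ has no zero.
\end{proposition}
\begin{proof}
Suppose that $\alpha\to0$ and $V_h(\xi)=0$.

Assume first that $\lambda\to0$, and apply Lemma \ref{lem:limits}. The measures $\eta^{-2}\Psi(E_\xi[h])\,dv$ have barycenter zero and converge to $\frac12|E[H]|^2dv$ away from $\infty$. As in Step 3 above, their masses are bounded. Thus $H$ is balanced and the sequence is tubular. By \eqref{eq:scales} and \eqref{eq:qint}, no mass concentrates at $\infty$, so $\xi_\infty$ is a critical point of $F_{P_1}$. This contradicts Proposition \ref{prop:tube}.

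Now assume that $\lambda\ge c$, and evaluate $a$ and $\omega$ at $\tau_0$. By \eqref{eq:slow}, $h=O_2(a\sigma^{-2})$ and $\partial_\tau h=\omega h+O_2(\delta a\sigma^{-3})$. Therefore $dF_h\,\zeta_X=2\omega F_h+O(\delta a^2)$, and $F_h$ is comparable to $a^2$. Lemma \ref{lem:GB} and \eqref{eq:Psi} give
\begin{equation}\label{eq:bulk}
0=a^{-2}V_h(\xi)\zeta_X=c_n\omega a^{-2}F_h+a^2D_4(h/a,\xi)+O(\delta+a^4).
\end{equation}
In particular $\omega\to0$. After translation, $h/a$ therefore tends to some $H\in\mathcal H$, and $\xi$ tends to a critical point of $F_H$.

If $\omega>0$ then $H=H_-$, and if $\omega<0$ then $H=H_+$. By Proposition \ref{prop:constants}(b), the first two terms on the right of \eqref{eq:bulk} do not have opposite signs, and $|\omega|+a^2\le C\delta$. On each end, $|\omega|$ increases monotonically from $0$ over an interval of length $O(1/\delta)$. Hence $|\omega|\le C\delta$ implies $a\ge c\alpha$. We obtain $\alpha^2\le C\alpha^3$, which is impossible.
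\end{proof}

\section{Exclusion of blow-up}\label{sec:blowup}
We fix $\alpha$ as in Proposition \ref{prop:nozero}, so that $h$ is a fixed smooth field. Suppose that $\eps\to0$ and that $\hat g=u^{4/(n-2)}g_\eps$ solves \eqref{eq:main}. In this section $p:=(n+2)/(n-2)$ and $\cD:=\eps t\,\Psi(\mathring A_{\hat g}/t)$, with the norm taken in $\hat g$.

\subsection{Bubbles}
\begin{lemma}\label{lem:local}
If $u$, possibly after a conformal rescaling, is bounded on a ball, then $\nabla\log u$ is bounded in $W^{1,q}$ on smaller balls, for every finite $q$.
\end{lemma}
\begin{proof}
Since $\cD\le\eps|\mathring A_{\hat g}|$, we have $|\Delta u|\le C\eps(|\nabla^2u|+|\nabla u|^2/u)+Cu$. By $W^{2,q}$ estimates, it suffices to bound $|\nabla\log u|$. If this fails, we select points and rescale so that $u(0)=1$, $|\nabla\log u(0)|=1$, and $|\nabla\log u|\le2$ on balls that exhaust $\R^n$. The $C^1$ limit is then a nonconstant positive harmonic function on $\R^n$, which is impossible.
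\end{proof}

For $\xi=(x_0,\lambda)$ we write $\hat g=(1+\varphi)^{4/(n-2)}\tilde g$ with $\tilde g:=g_\xi\exp(th)$. A \emph{bubble} is a sequence $\xi$ with $\lambda\to0$ such that $\varphi\to0$ in $C^1$ on compact sets of the rescaled coordinates. Caffarelli--Gidas--Spruck \cite{CGS} proved that the positive solutions of $-\Delta U=\frac{n(n-2)}4U^p$ on $\R^n$ are the functions $U_\xi=\Omega_\xi^{(n-2)/2}$. By Lemma \ref{lem:local}, the usual selection of points therefore produces a bubble wherever $u$ is unbounded.

For a bubble we use $\sigma=\lambda+\operatorname{dist}_{g_\xi}(\cdot,-x_0)$. It is comparable to $\lambda/(\lambda+d)$, where $d$ is the $g_c$-distance to $x_0$. Lemma \ref{lem:limits} holds with this $\sigma$, and we take $l=1$ if $x_0\not\to x_*$. We now have $\fh\le C$, and $\fh\ge c$ where $d\ge c$.

Where that lemma subtracts a Lie derivative, we instead pull back by a diffeomorphism, supported in the same ball, which removes the $1$-jet of the perturbation at $x_0$. We absorb the determinant into the conformal factor. The new perturbation satisfies the same bounds and has the same limit. Finally, we move $\xi$ by $o(1)$ so that $\chi\varphi$ is orthogonal to the first harmonics.

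Let $B:=\frac{n-2}{4(n-1)}(R_{\tilde g}-n(n-1))$ and $\cL:=-\Delta_{\tilde g}-n+B$. Equation \eqref{eq:main} reads
\begin{equation}\label{eq:phi}
\cL\varphi=\cN-B,\qquad\cN:=\tfrac{n(n-2)}4\bigl[(1+\cD)(1+\varphi)^p-1-p\varphi\bigr]\ge0.
\end{equation}
We put $\fm:=\int\cN$ and $e:=\sigma^{-2}\fh$. Then $B=O(te)$, and since $n$ is odd,
\[
\int e\le C\eta,\qquad\int\fh e\le C(\eta^2+\lambda^{n-2}).
\]
The operator $\cL$ is self-adjoint for $dv_{g_\xi}$. It is an $O(t)$ perturbation of $-\Delta-n$ in the weighted norms, so Lemma \ref{lem:linear} applies to it.

\begin{lemma}\label{lem:bubble}
Every bubble is tubular and satisfies $\fm\le C\eps t\eta^2$ and $\lambda^{n-2}\le C\eta^2$. The measures $\cN\,dv/(\eps t\eta^2)$ have barycenters tending to zero, and away from $\infty$ they converge to a positive multiple of $|E[H]|^2dv$.
\end{lemma}
\begin{proof}
\emph{Step 1: an upper bound for $\fm$.}
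We test \eqref{eq:phi} with the solution $Y=O_2(\fh)$ of $\cL Y=e\operatorname{sgn}\varphi+\chi\zeta$. This gives
\begin{equation}\label{eq:L1}
\int e|\varphi|\le C\fm+Ct(\eta^2+\lambda^{n-2}).
\end{equation}
Next we test with a first harmonic $\zeta$. We have $\cL\zeta=O(te)$, and the part of $B$ that is linear in $h$ is orthogonal to $\zeta$. Hence
\begin{equation}\label{eq:bary}
\Bigl|\int\zeta\cN\Bigr|\le Ct\fm+Ct^2(\eta^2+\lambda^{n-2}).
\end{equation}

Let $\mathcal K$ be a compact set in the rescaled coordinates. For a bounded source supported in $\mathcal K$, the solution $Y$ for $\cL$ differs from the bounded solution for the round operator by $O_2(t\fh)$. Testing with $Y$ gives $\int_{\mathcal K}|\varphi|\le C(\fm+t\eta)$. On $\mathcal K$ we have
\[
\cN\le C\varphi^2+C\cD,\qquad|\mathring A_{\hat g}|\le C(|\nabla^2\varphi|+|\nabla\varphi|+t\eta).
\]
Since $\varphi\to0$ and $\eps\to0$, interior estimates yield $\|\varphi\|_{W^{2,q}(\mathcal K)}\le C(\fm+t\eta)$. By \eqref{eq:Psi}, $\int_{\mathcal K}\cN\le o(1)\fm+C\eps t\eta^2$. We now use \eqref{eq:bary} with $\zeta(\infty)=1$ and $\mathcal K=\{\zeta\le\frac12\}$. Because $\cN\ge0$,
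\begin{equation}\label{eq:m}
\fm\le C\eps t\eta^2+Ct^2\lambda^{n-2}.
\end{equation}

\emph{Step 2: $\lambda^{n-2}\le C\eta^2$.}
Suppose that $\eta^2=o(\lambda^{n-2})$. Then $\fm=o(\eps t\lambda^{n-2})$. We work on compact subsets of $\Sph^n\setminus\{\lim x_0\}$, where $\lambda^{-2}\tilde g$ converges to a flat metric $\bar g$. In this step, norms and integrals refer to $\lambda^{-2}\tilde g$. By \eqref{eq:L1}, $\varphi=O(t)$ in $L^1_{\rm loc}$.

The Green representation of $u$, restricted to the core of the bubble, gives $1+\varphi\ge c$. Thus $w:=(1+\varphi)^{-2/(n-2)}$ is bounded, and $w-1=O(t)$ in $L^1_{\rm loc}$. Since $|\mathring A_{\hat g}|_{\hat g}\le\cD/\eps+t$,
\[
|\mathring\nabla^2w+w\mathring A_{\tilde g}|=\lambda^2w^{-1}|\mathring A_{\hat g}|_{\hat g}\le C\lambda^2\bigl(\cN/\eps+t(1+|\varphi|)\bigr).
\]
The local integral of the right side is $O(\lambda^{2-n}\fm/\eps+\lambda^2t)=o(t)$.

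Let $\psi$ be a distributional limit of $(w-1)/t$. The variation $h-2\psi\bar g$ of $\bar g$ then has vanishing linearized trace-free Ricci tensor. By the Bianchi identities, the components of $W[h]$ are harmonic on $(\R^n,\bar g)$. They decay at infinity, so $W[h]\equiv0$. This is false.

\emph{Step 3: the limit.}
We now have $\fm\le C\eps t\eta^2$. Hence $\varphi/(t\eta)$ converges in $W^{2,q}_{\rm loc}$ to a solution $\varphi_\infty$ of the linearized equation. By \eqref{eq:L1} and $e\ge c\eta\sigma^{-4}$, the function $\sigma^{-2}\varphi_\infty$ is integrable. By the proof of Lemma \ref{lem:linear}, $\frac2{n-2}\varphi_\infty$ is a scalar correction of $H$. It follows that $\mathring A_{\hat g}/(t\eta)\to E[H]$ in $L^q_{\rm loc}$. Since $t/\eps\to0$ and $\eta\to0$, the measures converge as stated. Their barycenters tend to zero by \eqref{eq:bary}. Thus $H$ is balanced, and Lemma \ref{lem:limits} applies.
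\end{proof}

\subsection{A single bubble}
\begin{proposition}\label{prop:bounded}
The sequence $u$ is bounded.
\end{proposition}
\begin{proof}
Otherwise there is a bubble. By Lemma \ref{lem:bubble}, every bubble lies in Stage IV, at distance $O(s)$ from $x_*$, with $s\to0^+$ and $\lambda$ comparable to $\ell$. By \eqref{eq:K} and \eqref{eq:germ},
\begin{equation}\label{eq:small}
\fm\le C\eta^2\le Cs^{n-15-\iota}(\lambda/s)^{n-2}=o\bigl((\lambda/s)^{n-2}\bigr).
\end{equation}

\emph{Step 1: there is no other concentration.}
Suppose that $(\lambda+d)^{(n-2)/2}u$ is unbounded. We then obtain a second bubble, with parameters $\lambda'$ and $s'$, at a distance much greater than $\lambda+\lambda'$ from the first. By symmetry we may assume $s\le s'$. On the core of the second bubble we have $1+\varphi\to\infty$, so $\cN\ge c(1+\varphi)^p$ there. Therefore
\[
\fm\ge c(\lambda\lambda'/s'^2)^{\frac{n-2}2}\ge c(\lambda/s)^{n-2},
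\]
which contradicts \eqref{eq:small}. Hence $(\lambda+d)^{(n-2)/2}u\le C$, and Lemma \ref{lem:local} gives $|\nabla\log(1+\varphi)|\le C/\sigma$.

Suppose next that $d^{(n-2)/2}u\ge c$ at points with $d/\lambda\to\infty$. The same bound then holds on a ball of radius $cd$, and $\fm\ge c\lambda^{(n-2)/2}$. This also contradicts \eqref{eq:small}, because $\lambda\le s^2$. We conclude that $\sigma^2|\varphi|^{p-1}\to0$ uniformly on $\Sph^n$.

\emph{Step 2: the expansion.}
By Step 1 and $\cD\le\eps|\mathring A_{\hat g}|_{\hat g}$, we have on the whole sphere
\[
\cN\le o(1)\bigl(\sigma^{-2}|\varphi|+\sigma^{-1}|\nabla\varphi|+|\nabla^2\varphi|\bigr)+C\eps te.
\]
Lemma \ref{lem:linear} gives $\varphi=O_2(t\fh)$. As $\fh\le C\min\{1,e\}$, both $\cN$ and the terms of \eqref{eq:phi} that are quadratic in $(th,\varphi)$ are $O_0(\eps t\min\{e,e^2\})$.

We have $e\le C(\eta\sigma^{-10}+q)$. By \eqref{eq:scales} and \eqref{eq:qint}, the measures of Lemma \ref{lem:bubble} do not concentrate at $\infty$. Hence $\xi_\infty$ is a critical point of $F_{P_1}$. We subtract from $\varphi$ its term of first order in $t$ and apply Lemma \ref{lem:linear} again. This shows that $\cD=\eps t\Psi(\tilde E)$, where
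\[
\tilde E=E_\xi[h]+O_0\bigl(\eps\eta^2\sigma^{-20}+\eps q\bigr).
\]
The present $\sigma$ dominates the distance to the poles. By \eqref{eq:scales}, the remainder is therefore of the type \eqref{eq:remainder}. Proposition \ref{prop:tube} gives
\begin{equation}\label{eq:contr}
\Bigl|\int\ell\zeta_X\Psi(\tilde E)\Bigr|\ge c\sigma_*^{n+1}.
\end{equation}

\emph{Step 3: the Kazdan--Warner identity.}
The field $X$ is a smooth conformal Killing field of $g_c$. As in \cite{BE}, the contracted Bianchi identity gives
\[
\frac{n-1}2\int\cD\,\dv_{\hat g}X\,dv_{\hat g}=\int\langle\mathring A_{\hat g},\nabla^{\hat g}X\rangle_{\hat g}\,dv_{\hat g}.
\]
We multiply this identity by $\ell/(\eps t)$.

The trace-free part of the Lie derivative of $\hat g$ along $X$ is $O(t|\partial_\tau h|)$. By the proof of Lemma \ref{lem:size}, $|\partial_\tau h|\le C\fh/s$. The right side is therefore bounded by $C(\ell/s)\int\fh e\le C\eta^2\ell/s$.

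On the left, $\dv_{\hat g}X=-n\zeta_X+\frac{2n}{n-2}X\log(1+\varphi)$, and $|\ell X|\le C\sigma^2$. The left side thus equals $-\frac{n(n-1)}2\int\ell\zeta_X\Psi(\tilde E)$, up to an error bounded by
\[
Ct\int\sigma\fh\min\{e,e^2\}\le Ct\int\sigma\min\{e,e^3\}\le Ct(\eta^3+\sigma_*^{n+1}).
\]
By \eqref{eq:scales}, $\int\ell\zeta_X\Psi(\tilde E)=o(\sigma_*^{n+1})$. This contradicts \eqref{eq:contr}.
\end{proof}

\section{Proofs of Theorems \ref{thm:main} and \ref{thm:form}}\label{sec:proofs}
We take the field $h$ of Section \ref{sec:construction}, with $\alpha$ as in Proposition \ref{prop:nozero}.

\begin{proof}[Proof of Theorem \ref{thm:form}]
The tensor $W[h]$ vanishes exactly at $x_*$, and $V_h$ has no zero by Proposition \ref{prop:nozero}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The pair $(f_\eps,\Gamma_\eps)$ is given by \eqref{eq:f}. For small $\eps$, the tensor $A_{g_\eps}$ is positive definite, so $\Lambda(A_{g_\eps})\in\Gamma_\eps$.

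Suppose that \eqref{eq:main} has solutions $u^{4/(n-2)}g_\eps$ along a sequence $\eps\to0$. By Proposition \ref{prop:bounded} and Lemma \ref{lem:local}, $u/\max u$ converges in $C^1$ to a positive function. The maximum cannot tend to zero, because the conformal Laplacian of $g_c$ has no kernel. Hence $u$ converges to the conformal factor of a metric in $[g_c]$ with scalar curvature $n(n-1)$. By Obata's theorem \cite{O}, every such metric is round, so the limit is some $g_{\xi_0}$.

We choose $\xi\to\xi_0$ so that $\chi\varphi$ is orthogonal to the first harmonics, and use \eqref{eq:phi} with $\sigma_0=1$. Lemma \ref{lem:linear} gives $\varphi=O(t)$ in $W^{2,q}$, and then $\mathring A_{\hat g}/t\to E_{\xi_0}[h]$ in $L^q$. Testing with a first harmonic gives $\int\zeta\cN=O(t^2)$. We divide by $\eps t$ and use $t/\eps\to0$ to obtain $V_h(\xi_0)=0$. This contradicts Theorem \ref{thm:form}.
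\end{proof}

\end{document}
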